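# Rigidity of generalized CCR flows and the classification of Tsirelson's type III product systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every isomorphism between the product systems of two generalized CCR flows preserves the Weyl operators. This classifies these flows up to cocycle conjugacy by their one-particle data, including those of type III. Tsirelson's off-white noises with spectral densities $e^h$ and $e^k$ give isomorphic product systems exactly when $k-h$ or $k+h$ lies in $\mathbb R+L^2(\mathbb R)$. We also obtain prime $E_0$-semigroups of type III, compute their gauge groups, and show that type III $E_0$-semigroups are not classifiable by countable structures.

## 1. Introduction

### The problem and previous results

The basic problem about $E_0$-semigroups on $B(H)$ is to classify them up to cocycle conjugacy. Arveson reduced it to the classification of product systems and solved it in type I [A1]. The first example of type III, meaning without units, is due to Powers [P].

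Tsirelson constructed a continuum of type III examples from Gaussian "off-white noises" [T1, T2, T3]. Bhat and Srinivasan axiomatized the construction by *sum systems* [BS]. Izumi and Srinivasan described the resulting semigroups, the *generalized CCR flows* [I1, IS1]. See [I3] for a survey. The following was known about their classification.

* Isomorphic sum systems give isomorphic product systems [BS, IS1].
* Every generalized CCR flow is of type I or III, and there is a necessary and sufficient criterion for type I [BS, IS1, I2]. So the isomorphism problem was solved when one of the two flows is of type I.
* Certain uncountable families of type III flows can be separated by partial invariants. These are limits of local algebras [T1, T3, BS] and the types of the factors attached to open sets [IS1].

To my knowledge, no necessary and sufficient condition was known for two type III generalized CCR flows to be cocycle conjugate. We give one.

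### Results

Let $Z$ be a separable complex Hilbert space, with inner product linear in the first variable. Let $J$ be multiplication by $i$, and put
$$(z,w)=\operatorname{Re}\langle z,w\rangle,\qquad \sigma(z,w)=\operatorname{Im}\langle z,w\rangle=(z,Jw).$$
Operators on $Z$ are real-linear, and $A^\top$ denotes the real adjoint. An *equivalence operator* is a bounded invertible $A$ such that $A^\top A-1$ is Hilbert–Schmidt. The Weyl operators on the symmetric Fock space $\Gamma(Z)$, with vacuum $\Omega$, satisfy
$$W(z)W(w)=e^{i\sigma(z,w)}W(z+w),\qquad \langle W(z)\Omega,\Omega\rangle=e^{-\|z\|^2/2}.$$

A *Bogoliubov flow* is an $E_0$-semigroup $\alpha^R$ on $B(\Gamma(Z))$ with $\alpha^R_t(W(z))=W(R_tz)$. Here $R$ is a $C_0$-semigroup preserving $\sigma$, and each $R_tJ-JR_t$ is Hilbert–Schmidt. The generalized CCR flows are the case
$$Z=G+iG,\qquad R_t(x+iy)=S_tx+iT_ty,$$
where $S,T$ are $C_0$-semigroups on a real Hilbert space $G$, $T_t^\top S_t=1$, and $S_t-T_t$ is Hilbert–Schmidt.

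Put $Z_t=\{z:\sigma(z,R_tZ)=0\}$ and $Z_{\rm loc}=\bigcup_tZ_t$. A *local isomorphism* from $R$ to $R'$ is a real-linear bijection $L:Z_{\rm loc}\to Z'_{\rm loc}$ that preserves $\sigma$, satisfies $LR_t=R_t'L$, and restricts to an equivalence operator $Z_t\to Z_t'$ for every $t$.

**Theorem A.** *Two Bogoliubov flows $\alpha^R,\alpha^{R'}$ are cocycle conjugate if and only if there is a local isomorphism from $R$ to $R'$. Every isomorphism of their product systems carries $W(z)$, $z\in Z_{\rm loc}$, to $\chi(z)W(Lz)$, for a unique local isomorphism $L$ and a unique character $\chi$.*

The *index* of a generalized CCR flow means the index of its sum system, recalled in §5. It is not Arveson's index, which gives no information in type III. An $E_0$-semigroup is *trivial* if it consists of automorphisms. It is *prime* if it is not cocycle conjugate to a tensor product of two nontrivial ones.

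**Theorem B.** *The index of a generalized CCR flow is a cocycle conjugacy invariant. A flow of finite index $n$ is not cocycle conjugate to a tensor product of more than $n$ nontrivial $E_0$-semigroups. In particular, every flow of index one is prime.*

Prime examples of type II are known [L, JMP]. I know of no earlier one of type III.

Let $\mathfrak B$ be the space of real, even, measurable functions on $\mathbb R$ with
$$[h]^2:=\iint\frac{|h(\lambda)-h(\mu)|^2}{|\lambda-\mu|^2}\,d\lambda\,d\mu<\infty .$$
For $h\in\mathfrak B$, let $\alpha^h$ be the generalized CCR flow of the off-white noise with spectral density $e^h$ (see §6). Put $\mathcal N=\mathbb R+L^2(\mathbb R)$. Write $h\approx k$ if $k-h\in\mathcal N$ or $k+h\in\mathcal N$.

**Theorem C.** *Let all functions below belong to $\mathfrak B$.*

1. *The flows $\alpha^h$ and $\alpha^k$ are cocycle conjugate if and only if $h\approx k$. Each $\alpha^h$ is prime, and it is of type III exactly when $h\notin\mathcal N$.*
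2. *The flows $\bigotimes_{i=1}^p\alpha^{h_i}$ and $\bigotimes_{j=1}^q\alpha^{k_j}$ are cocycle conjugate if and only if $p=q$ and, after a permutation, $h_i\approx k_i$ for all $i$.*
3. *If $h\notin\mathcal N$, the gauge group of $\alpha^h$ (the automorphism group of its product system) is $\mathrm{Heis}_3(\mathbb R)\rtimes\mathbb Z/2$.*

For example, the functions $c(1+\lambda^2)^{-\beta/2}$, with $c>0$ and $0<\beta\le\frac12$, give prime type III flows, no two of which are cocycle conjugate. The lack of information about the automorphism groups of Tsirelson's systems was pointed out in [BS].

**Theorem D.** *Prime $E_0$-semigroups of type III are not classifiable by countable structures up to cocycle conjugacy. In particular, their classification is not smooth.*

These results do not classify the other known type III families, namely Toeplitz CAR flows [P, IS2] and random-set systems [F].

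### Method

The strategy comes from Sundar's proof that a multiparameter CCR flow remembers its isometric representation [Su]; see also [Sr]. Sundar recognizes the exponential vectors intrinsically, as the vectors that decompose along every partition. Arveson's logarithm then recovers the one-particle space without coordinates. This yields injectivity, the local cocycles and a criterion for primeness.

In type III there are no decomposable vectors, so we apply this strategy to operators. A Weyl operator still decomposes along every partition. Truncating the logarithms of its factors approximates it by products of $O(N)$ local unitaries, each within $O(N^{-3/8})$ of the identity in norm. Since $N\cdot N^{-9/8}\to0$, all double commutators of unitaries with this property are trivial. It follows that the property characterizes the Weyl operators.

The commutator estimate is the classical one from the theorems of Jordan and Zassenhaus. The final passage from Weyl operators to a linear map, through Shale's theorem, is as in the type I criterion of [IS1].

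## 2. Preliminaries

### Product systems

The product system of $\alpha$ is
$$E_t=\{V\in B(H):\alpha_t(X)V=VX\text{ for all }X\in B(H)\}.$$
We use two theorems of Arveson [A1, A2].

* Two $E_0$-semigroups are cocycle conjugate if and only if their product systems are isomorphic.
* Every Borel function $m:(0,\infty)^2\to\mathbb T$ satisfying $m(r,s)m(r+s,t)=m(r,s+t)m(s,t)$ has the form $f(s)f(t)/f(s+t)$, with $f:(0,\infty)\to\mathbb T$ Borel.

Put $\mathcal M_{[0,t]}=\alpha_t(B(H))'$ and $\mathcal M_{[s,s+t]}=\alpha_s(\mathcal M_{[0,t]})$. Algebras of non-overlapping intervals commute. Left multiplication identifies $\mathcal M_{[0,t]}$ with $B(E_t)$. Under $E_{s+t}=E_s\otimes E_t$, the operator $a\alpha_s(b)$ corresponds to $a\otimes b$.

An isomorphism $\theta$ of product systems therefore induces compatible normal $*$-isomorphisms $\Theta=\operatorname{Ad}\theta_t$ of the algebras $\mathcal M_{[0,t]}$. These intertwine the two semigroups and map each $\mathcal M_I$ onto its counterpart. This is the meaning of "carries" in Theorem A.

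### The one-particle space

Write $A\equiv B$ when $A-B$ is Hilbert–Schmidt. Equivalence operators are closed under products, inverses and adjoints. If $A$ preserves $\sigma$, then
$$A^\top A-1=A^\top(AJ-JA)J^{-1}.\tag{1}$$
So a bounded symplectic bijection is an equivalence operator if and only if $AJ\equiv JA$. *Shale's theorem* [Sh] says that this holds if and only if some unitary between the Fock spaces conjugates $W(z)$ to $W(Az)$ for all $z$.

Fix a Bogoliubov flow. Let $A^\#=J^{-1}A^\top J$ be the adjoint with respect to $\sigma$. Then $R_t^\#R_t=1$. Put
$$P_t=1-R_tR_t^\#,\qquad P_{[s,t]}=P_t-P_s,\qquad Z_I=P_IZ .$$
The $P_t$ are idempotents with range $Z_t$. They depend strongly continuously on $t$, because $R^\top$ is also a $C_0$-semigroup. Directly from the definitions,
$$P_t^\#=P_t,\qquad P_sP_t=P_{\min(s,t)},\qquad P_{s+I}=R_sP_IR_s^\#,\qquad JP_t\equiv P_tJ.\tag{2}$$
In particular, the spaces $Z_I$ of non-overlapping intervals are $\sigma$-orthogonal.

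**Lemma 2.1.** *The space $Z_t$ has a complex Hilbert space structure with symplectic form $\sigma$, such that the identity is an equivalence operator between the old and new real inner products. The map $W(z)\mapsto W(z)$ extends to an isomorphism $B(\Gamma(Z_t))\to\mathcal M_{[0,t]}$.*

*Proof.* Let $Q$ be the real orthogonal projection onto $Z_t$, and put $D=QJ|_{Z_t}$. Then $D$ is skew-adjoint and $\sigma(x,y)=(x,Dy)$ on $Z_t$. For $x\in Z_t$,
$$\|x\|^2=\sigma(P_tJx,x)\le\|P_t\|\,\|x\|\,\|Dx\|,$$
so $D$ is invertible. The operator
$$C=(1-Q)J|_{Z_t}=(1-Q)(JP_t-P_tJ)|_{Z_t}$$
is Hilbert–Schmidt, and $1-D^\top D=C^\top C$. Hence $|D|\equiv1$. The real inner product $(x,|D|y)$ and the complex structure $D|D|^{-1}$ have the required properties.

The map $Z_t\oplus Z\to Z$, $x\oplus y\mapsto x+R_ty$, is a bounded symplectic bijection. By (1), $R_t^\top R_t\equiv1$. The cross term
$$(x,R_ty)=\sigma\big(x,(J^{-1}R_t-R_tJ^{-1})y\big)$$
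is a Hilbert–Schmidt form. So the map is an equivalence operator. Shale's theorem gives a unitary $U$ with
$$U\big(W(x)\otimes W(y)\big)U^*=W(x+R_ty).$$
Then $\alpha_t(X)=U(1\otimes X)U^*$ for all $X$, and the second assertion follows by taking commutants. ∎

Thus $\mathcal M_I$ is a type I factor generated by $W(Z_I)$. Also, every continuous character of $Z_t$ equals $e^{2i\sigma(c,\cdot)}$ for a unique $c\in Z_t$.

## 3. An intrinsic description of the Weyl operators

Fix $T>0$ and put $\delta_n=2^{-3n/8}$. A sequence $\pi=(\pi_n)$ of partitions of $[0,T]$ into intervals is *admissible* if $\#\pi_n=O(2^n)$. A sequence $\pi'$ *refines* $\pi$ if $\pi_n'$ refines $\pi_n$ for each $n$. Finitely many admissible sequences have a common admissible refinement.

The next definition and lemma apply to any $E_0$-semigroup.

**Definition.** A unitary $u\in\mathcal M_{[0,T]}$ is *small along* $\pi$ if there are unitaries $u_{n,I}\in\mathcal M_I$, for $I\in\pi_n$, such that
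$$\max_{I\in\pi_n}\|u_{n,I}-1\|=O(\delta_n),\qquad \prod_{I\in\pi_n}u_{n,I}\to u\quad\text{strongly}.$$
It is *diffusive* if there is an admissible $\pi$ such that $u$ is small along every admissible refinement of $\pi$.

Isomorphisms of product systems preserve diffusive unitaries, since $\Theta$ is isometric, normal, and preserves the algebras $\mathcal M_I$. Write $[u,v]=uvu^*v^*$.

**Lemma 3.1.** *If $u,v,w$ are diffusive, then $[[u,v],w]=1$.*

*Proof.* All three are small along one admissible sequence $\pi$. Let $u_n,v_n,w_n$ be the approximating products. Algebras of different intervals of $\pi_n$ commute, so
$$[[u_n,v_n],w_n]=\prod_{I\in\pi_n}[[u_{n,I},v_{n,I}],w_{n,I}].$$
For unitaries $a,b$ we have
$$\|[a,b]-1\|=\|ab-ba\|\le2\|a-1\|\,\|b-1\|.$$
Each factor in the product is therefore within $O(\delta_n^3)$ of $1$. Hence
$$\|[[u_n,v_n],w_n]-1\|=O(2^n\delta_n^3)=O(2^{-n/8}).$$
The unitary group is a topological group in the strong topology, so we may pass to the limit. ∎

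Now return to a Bogoliubov flow.

**Lemma 3.2.** *For each $z\in Z_T$ there is an admissible $\pi$, with $\#\pi_n\ge2^n$, such that every refinement $\pi'$ satisfies*
$$\max_{I\in\pi_n'}\|P_Iz\|=O(2^{-2n/5}).$$

*Proof.* **Step 1: short adjacent intervals are almost orthogonal.** Let $s\in[1,2]$, $0<\varepsilon\le1$, $x\in Z_{[s-\varepsilon,s]}$ and $y\in Z_{[s,s+\varepsilon]}$. Since $P_sx=x$ and $P_sy=0$,
$$(x,y)=\sigma(Jx,y)=\sigma\big((JP_s-P_sJ)P_{[s-\varepsilon,s]}x,\;y\big).$$
The operator $JP_s-P_sJ$ is compact, and $P_{[s-\varepsilon,s]}^\top=JP_{[s-\varepsilon,s]}J^{-1}$ tends strongly to $0$ as $\varepsilon\to0$. Hence $\|(JP_s-P_sJ)P_{[s-\varepsilon,s]}\|\to0$.

Let $F_m$ be the set of $s\in[1,2]$ such that
$$\big|(P_{[s-1/m,s]}x,\,P_{[s,s+1/m]}y)\big|\le\tfrac18\,\|P_{[s-1/m,s]}x\|\,\|P_{[s,s+1/m]}y\|\quad\text{for all }x,y\in Z.$$
We have just shown that these sets cover $[1,2]$. They are closed, by strong continuity. By Baire's theorem, some $F_m$ contains an interval $I_0=[a,a+\ell]$. We may assume that $0<\ell\le1/m$ and that $T/\ell$ is an integer.

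**Step 2: bisection.** Let $x\in Z_{I_0}$. By continuity, any interval $I\subset I_0$ splits into two intervals $I',I''$ with $\|P_{I'}x\|=\|P_{I''}x\|$. Step 1 gives
$$\|P_Ix\|^2\ge\tfrac74\|P_{I'}x\|^2 .$$
Repeated splitting yields a partition of $I_0$ into $2^n$ intervals, on each of which
$$\|P_Ix\|\le(7/4)^{-n/2}\|x\|\le2^{-2n/5}\|x\|.$$
The last inequality holds because $(7/4)^5>16$.

**Step 3: translation.** By (2), $R_bR_a^\#$ is a bounded isomorphism $Z_{I_0}\to Z_{[b,b+\ell]}$, and it intertwines each $P_I$ with its translate. So Step 2 holds, up to a constant, on each of the $T/\ell$ consecutive intervals of length $\ell$ in $[0,T]$. Joining the resulting partitions gives $\pi_n$. The estimate passes to refinements because $\sup_{I\subset[0,T]}\|P_I\|<\infty$. ∎

**Lemma 3.3.** *For $z\in Z_T$ and $\zeta\in\mathbb T$, the unitary $\zeta W(z)$ is diffusive.*

*Proof.* Let $\pi'$ be an admissible refinement of the sequence in Lemma 3.2. For $I\in\pi'_n$, let $X_I$ be the self-adjoint operator with $e^{isX_I}=W(sP_Iz)$ for all real $s$. It is affiliated with $\mathcal M_I$, and $W(z)=\prod_Ie^{iX_I}$. Define
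$$q_I=1_{[-\delta_n,\delta_n]}(X_I),\qquad u_{n,I}=e^{iX_Iq_I},\qquad Q_n=\prod_Iq_I,\qquad u_n=\prod_Iu_{n,I}.$$
Then $\|u_{n,I}-1\|\le\delta_n$ and $u_nQ_n=W(z)Q_n$. To prove $u_n\to W(z)$ strongly, it suffices to prove $Q_n\to1$ strongly.

Fix $w\in Z$ and let $\xi=W(w)\Omega$. In this state $X_I$ is Gaussian, with variance $\|P_Iz\|^2$ and mean of modulus at most $2\|w\|\,\|P_Iz\|$. By Lemma 3.2, $\|P_Iz\|/\delta_n=O(2^{-n/40})$ uniformly in $I$. So there is $c>0$ such that, for large $n$,
$$\|(1-Q_n)\xi\|^2\le\sum_{I\in\pi_n'}\|(1-q_I)\xi\|^2\le2\,\#\pi_n'\,\exp(-c\,2^{n/20})\longrightarrow0 .$$
The vectors $W(w)\Omega$ are total, so $Q_n\to1$ strongly.

Finally, the phase $\zeta$ can be divided evenly among the factors, of which there are at least $2^n$. ∎

**Theorem 3.4.** *The diffusive unitaries in $\mathcal M_{[0,T]}$ are exactly the operators $\zeta W(z)$ with $\zeta\in\mathbb T$ and $z\in Z_T$.*

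*Proof.* Let $u$ be diffusive and $z\in Z_T$. By Lemmas 3.1 and 3.3, $[u,W(z)]$ commutes with $W(Z_T)$. It is therefore central in the factor $\mathcal M_{[0,T]}$. So $uW(z)u^*=\chi(z)W(z)$ for a scalar $\chi(z)$.

The function $\chi$ is a continuous character of $Z_T$, hence equals $e^{2i\sigma(c,\cdot)}$ for some $c\in Z_T$. Then $W(c)^*u$ commutes with $W(Z_T)$, so it is a scalar. The converse is Lemma 3.3. ∎

## 4. Proof of Theorem A

**From an isomorphism to $L$.** Let $\theta$ be an isomorphism of the product systems. By Theorem 3.4, for $z\in Z_t$,
$$\Theta(W(z))=\chi(z)W(Lz)$$
with unique $\chi(z)\in\mathbb T$ and $Lz\in Z'_t$. These do not depend on $t$. The Weyl relations show that $L$ is additive. Applying the same argument to $\theta^{-1}$ shows that $L$ maps $Z_t$ bijectively onto $Z_t'$.

If $z_n\to0$ in $Z_t$, then $\Theta(W(z_n))\to1$ strongly. Taking absolute values of vacuum expectations gives $e^{-\|Lz_n\|^2/2}\to1$. So $L$ is continuous on $Z_t$, and hence real-linear and bounded there.

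Comparing commutators gives $e^{2is\sigma(z,w)}=e^{2is\sigma(Lz,Lw)}$ for all real $s$. Thus $L$ preserves $\sigma$, and $\chi$ is a character, continuous on each $Z_t$. Since $\Theta$ intertwines the flows,
$$LR_s=R_s'L,\qquad \chi\circ R_s=\chi .$$

On $Z_t$, write $\chi=e^{2i\sigma(c,\cdot)}$. Then $\Theta\circ\operatorname{Ad}W(c)^*$ sends $W(z)$ to $W(Lz)$. By Lemma 2.1 it is an isomorphism $B(\Gamma(Z_t))\to B(\Gamma(Z_t'))$, so it is implemented by a unitary. By Shale's theorem and Lemma 2.1, $L|_{Z_t}$ is an equivalence operator. So $L$ is a local isomorphism.

**From $L$ to an isomorphism.** Let $L$ be a local isomorphism. The case of trivial flows is immediate, so assume that they are nontrivial. Lemma 2.1 and Shale's theorem give unitaries $\theta_t:E_t\to E_t'$ conjugating $W(z)$ to $W(Lz)$ for $z\in Z_t$. Each is unique up to a phase.

They can be chosen to be Borel in $t$. Trivialize both product systems as Borel bundles $(0,\infty)\times\ell^2$. Require the first nonzero matrix entry of $\theta_t$, in a fixed enumeration, to be positive. The intertwining condition needs checking only on $W(P_tz)$, with $z$ in a countable dense subset of $Z$. These are countably many Borel conditions on $(t,\theta_t)$. So $t\mapsto\theta_t$ has Borel graph and is Borel.

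Both $\theta_s\otimes\theta_t$ and $\theta_{s+t}$ conjugate
$$W(x+R_sy)=W(x)\,\alpha_s(W(y))\qquad(x\in Z_s,\ y\in Z_t)$$
to $W(Lx+R_s'Ly)$. Since $Z_{s+t}=Z_s+R_sZ_t$, they differ by a scalar $m(s,t)$. The function $m$ is Borel, and it satisfies the multiplier identity by associativity. Arveson's theorem on multipliers lets us change the phases so that $m=1$. Then $\theta$ is an isomorphism, inducing $L$ and $\chi=1$. ∎

## 5. Index and tensor factors

An *addit* is a weakly measurable family $c_t\in Z_t$ with $c_{s+t}=c_s+R_sc_t$. Let $\mathcal A$ be the real vector space of addits, and put $c_{[s,t]}=c_t-c_s\in Z_{[s,t]}$. For $c,c'\in\mathcal A$, the function $t\mapsto\sigma(c_t,c_t')$ is additive and measurable. It therefore equals $t\,\omega(c,c')$ for an alternating form $\omega$. By (2),
$$\sigma(c_t,c'_I)=|I|\,\omega(c,c')\qquad(I\subset[0,t]).\tag{3}$$
A local isomorphism induces a linear isomorphism of the spaces of addits, preserving $\omega$.

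For a generalized CCR flow, $Z_t=\ker T_t^\top+i\ker S_t^\top$. The real and imaginary parts of addits are the real and imaginary additive cocycles of [IS1, I2]. We use the following results from [I2, §3], which build on [BS].

* The spaces of real and of imaginary additive cocycles have the same dimension in $\{0,1,\dots,\infty\}$. This is the *index*. So the index is $\frac12\dim\mathcal A$.
* The vectors $c_I$, with $c\in\mathcal A$ and $I\subset[0,t]$, span a dense real subspace of $Z_t$.
* The flow is of type I or type III.

By (3) and the second result, $\omega$ is nondegenerate.

*Proof of Theorem B.* By Theorem A, $\dim\mathcal A$ is a cocycle conjugacy invariant. Hence so is the index.

Suppose that the product system factors as $E\cong E^1\otimes\dots\otimes E^r$, with every factor nontrivial. Fix $j$. Write $\mathcal M_{[0,t]}=\mathcal B_j\otimes\mathcal C_j$, where $\mathcal B_j=B(E_t^j)$ and $\mathcal C_j$ comes from the other factors.

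Exchanging the two copies of $E^j$ is an automorphism of $E\otimes E$, which is the product system of $\alpha^{R\oplus R}$. By Theorem A, the induced map satisfies
$$\Theta(W(z)\otimes1)=\chi(z)\,W(a_jz)\otimes W(b_jz)\qquad(z\in Z_t).\tag{4}$$
Here $a_j,b_j$ are real-linear, map each $Z_t$ boundedly into itself, and commute with $R$. So they act on $\mathcal A$.

In $\mathcal B_j\otimes\mathcal C_j\otimes\mathcal B_j\otimes\mathcal C_j$, the left side of (4) acts trivially on the first and fourth factors. Therefore
$$W(a_jz)\in\mathcal C_j,\qquad W(b_jz)\in\mathcal B_j .$$
Undoing the exchange gives $W(z)=\chi(z)W(b_jz)W(a_jz)$. Hence $a_j+b_j=1$.

If the Weyl operators of two real subspaces commute, the subspaces are $\sigma$-orthogonal. So $b_j\mathcal A$ is $\omega$-orthogonal to $a_j\mathcal A$, and to $b_i\mathcal A$ for $i\ne j$. Since $\mathcal A=a_j\mathcal A+b_j\mathcal A$, the form $\omega$ is nondegenerate on $b_j\mathcal A$.

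Moreover $b_j\mathcal A\neq0$. Otherwise $b_j=0$ by density, so $W(Z_t)\subset\mathcal C_j$ for all $t$, and $E^j$ would be trivial.

Thus $\mathcal A$ contains $r$ mutually orthogonal nonzero symplectic subspaces. It follows that $2r\le\dim\mathcal A$. ∎

## 6. Off-white noises

### The model

In this section $L^2$ spaces of the time variable are real, and $S_t$ is the right shift. Let $\mathcal D_t$ be the space of real functions of bounded variation supported in $[0,t]$, and put $\mathcal D=\bigcup_t\mathcal D_t$.

We use Tsirelson's description of off-white noises ([T2, §3], [T3, §9]), which rests on a theorem of Ibragimov and Solev. For $h\in\mathfrak B$,
$$\int e^{\pm h(\lambda)}\frac{d\lambda}{1+\lambda^2}<\infty.\tag{5}$$
Moreover, complete the step functions on $\mathbb R$ in the norm given by
$$\|f\|_h^2=\frac1{2\pi}\int|\hat f(\lambda)|^2e^{h(\lambda)}\,d\lambda .$$
Then addition is an equivalence operator from the direct sum of the past and future subspaces onto the completion. By (5) and dominated convergence, step functions are $\|\cdot\|_h$-dense in $\mathcal D_t$.

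Define an outer function on the right half-plane by
$$M_h(\zeta)=\exp\Big(\frac1{2\pi}\int\frac{\zeta\,h(\lambda)}{\zeta^2+\lambda^2}\,d\lambda\Big).$$
It is real on the positive axis. It satisfies $|M_h(i\lambda)|^2=e^{h(\lambda)}$, $M_{h+k}=M_hM_k$, and $M_h/(1+\zeta)\in H^2$.

For $f\in\mathcal D$, let $B_hf\in L^2(0,\infty)$ be the function whose Laplace transform is $M_h$ times that of $f$. Then $\|B_hf\|=\|f\|_h$ and $B_hS_t=S_tB_h$. The range of $B_h$ is dense because $M_h$ is outer.

The closures $G_t^h$ of $B_h\mathcal D_t$ in $G=L^2(0,\infty)$ form Tsirelson's sum system. By [IS1, §3], its product system is that of the generalized CCR flow $\alpha^h$ given by $S$ and the semigroup $T$ determined by
$$T_t^\top B_hf=B_hS_t^\top f\qquad(f\in\mathcal D).$$
For this flow, $Z_t=G_t^h+iL^2(0,t)$.

### Coordinates

Fix $t$, and let $r_h:G_t^h\to L^2(0,t)$ be restriction. It is bijective, because $G$ is the direct sum of $G_t^h$ and $S_tG$. Also
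$$\|\xi\|^2-\|r_h\xi\|^2=\|S_t^\top\xi\|^2=\|(S_t-T_t)^\top\xi\|^2\qquad(\xi\in G_t^h).$$
So $r_h$ is an equivalence operator. Hence $\xi+i\eta\mapsto r_h\xi+i\eta$ is a symplectic equivalence operator from $Z_t$ onto $L^2(0,t)+iL^2(0,t)$. We call it the *coordinate map*.

Let $\rho$ be the reflection of $(0,t)$. On $\mathcal D_t$ define
$$V_h=r_hB_h,\qquad Y_h=\rho V_{-h}\rho .$$
Both have dense range in $L^2(0,t)$. Since $M_hM_{-h}=1$, for $x\in\mathcal D$ and $y\in\mathcal D_t$ we have
$$(B_hx,Y_hy)=(B_hx*B_{-h}\rho y)(t)=(x*\rho y)(t)=\int xy.\tag{6}$$
By (6), $Y_hy$ does not depend on $t$, and $Y_hS_s=T_sY_h$.

Put $\iota_h(x,y)=B_hx+iY_hy$. This map intertwines the shift with $R$ and sends $\mathcal D_t^2$ onto a dense subspace of $Z_t$. It pulls $\sigma$ back to the form $\int(yx'-xy')$, which does not depend on $h$.

Each $v\in\mathbb R^2$ gives an addit $\iota_h(1_{(0,t)}v)$, and the increments of these addits span a dense subspace of each $Z_t$. By (3), an addit that is $\omega$-orthogonal to all of them vanishes. So $\mathcal A=\mathbb R^2$, and $\alpha^h$ has index one. In the same way, $\mathcal A=\mathbb R^{2p}$ for a tensor product of $p$ such flows.

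### Sufficiency

**Lemma 6.1.** *The map $\iota_h(x,y)\mapsto\iota_{-h}(-y,x)$ extends to a local isomorphism. If $h\approx k$, then $\alpha^h$ and $\alpha^k$ are cocycle conjugate.*

*Proof.* Reflection preserves $\|\cdot\|_{\pm h}$, and $r_{\pm h}$ are equivalence operators. Hence the maps
$$V_hx\mapsto \rho V_h\rho x=Y_{-h}x,\qquad Y_hy=\rho V_{-h}\rho y\mapsto V_{-h}y$$
extend to equivalence operators on $L^2(0,t)$. Up to sign, these are the two components of the given map in coordinates. The map also preserves $\sigma$ and intertwines the shifts. This proves the first assertion.

Adding a constant to $h$ multiplies $B_h$ by a scalar and leaves $T$ unchanged. It therefore remains to treat the case $d=k-h\in L^2(\mathbb R)$.

Here $d$ lies in the Sobolev space $W^{1/2,2}(\mathbb R)$. The function $F=\log M_d$ belongs to $H^2$. Its boundary function is a Riesz projection of $d$, so it also lies in $W^{1/2,2}(\mathbb R)$. The critical Sobolev inequality gives $\|F\|_p\le C\sqrt p$ for $2\le p<\infty$. Thus $F^n\in H^2$ with $\|F^n\|_2\le(C\sqrt{2n})^n$, and
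$$M_d-1=\sum_{n\ge1}F^n/n!\in H^2 .$$

So $M_d-1$ is the Laplace transform of some $\kappa\in L^2(0,\infty)$. On $(0,t)$ we get $V_k=AV_h$, where $A-1$ is convolution by $\kappa$ and is Hilbert–Schmidt. Exchanging $h$ and $k$ shows that $A$ is invertible. By (6), $Y_k=(A^\top)^{-1}Y_h$. Hence $\iota_h(x,y)\mapsto\iota_k(x,y)$ extends to a local isomorphism, and Theorem A applies. ∎

### Necessity

From now on the coordinates are taken at $t=1$.

**Lemma 6.2.** *Let $A$ be a bounded operator on $L^2(0,1)$ with $AV_h=V_k$ on $\mathcal D_1$. Then $A$ is not Hilbert–Schmidt. If $A$ is an equivalence operator, then $k-h\in L^2(\mathbb R)$.*

*Proof.* Put $d=k-h$, and let $\star$ be convolution truncated to $(0,1)$. The maps $V_h,V_k$ commute with the truncated shifts, and $V_h$ has dense range. So $A$ commutes with the truncated shifts, and $A(v\star w)=v\star Aw$ for all $v,w\in L^2(0,1)$. For $f,g\in\mathcal D_1$,
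$$V_hg\star Af=f\star AV_hg=f\star V_kg=V_hg\star V_df.$$
The last equality uses $M_k=M_hM_d$. By density we may replace $V_hg$ by the constant function $1$, which gives $Af=V_df$. Hence $B_df=r_d^{-1}Af$.

Complexify, and take $f_\mu(s)=e^{i\mu s}1_{(0,1)}(s)$. Let $K(\lambda)=2\sin^2(\lambda/2)/(\pi\lambda^2)$, which is a probability density. Then
$$(e^d*K)(\mu)=\|B_df_\mu\|^2=\|r_d^{-1}Af_\mu\|^2.\tag{7}$$
For any Hilbert–Schmidt operator $C$ defined on $L^2(0,1)$, Plancherel's theorem gives
$$\int\|Cf_\mu\|^2d\mu=2\pi\|C\|_{\rm HS}^2.\tag{8}$$

Suppose that $A$ is Hilbert–Schmidt. Then (7) and (8) give $\int e^d<\infty$. With (5) and the Cauchy–Schwarz inequality, this gives
$$\int\frac{d\lambda}{\sqrt{1+\lambda^2}}\le\Big(\int e^d\Big)^{1/2}\Big(\int\frac{e^{-d}}{1+\lambda^2}\Big)^{1/2}<\infty,$$
which is false.

Suppose now that $A$ is an equivalence operator. Then $C=(r_d^{-1}A)^\top(r_d^{-1}A)-1$ is Hilbert–Schmidt. By (7),
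$$\big((e^d-1)*K\big)(\mu)=\langle Cf_\mu,f_\mu\rangle,$$
and by (8) this function is in $L^2(\mathbb R)$. Exchanging $h$ and $k$ shows that $(e^{-d}-1)*K\in L^2(\mathbb R)$ as well. Since $1-e^{-d}\le d\le e^d-1$, we get $d*K\in L^2(\mathbb R)$. Finally,
$$\|d-d*K\|_2^2\le\iint|d(\lambda)-d(\mu)|^2K(\lambda-\mu)\,d\lambda\,d\mu\le\tfrac2\pi[d]^2<\infty .$$
So $d\in L^2(\mathbb R)$. ∎

**Lemma 6.3.** *Let $\gamma$ be a real $2\times2$ matrix. Suppose that the map $\iota_h(f)\mapsto\iota_k(\gamma f)$, for $f\in\mathcal D_1^2$, is given in coordinates by a bounded operator $\Lambda$ with $\Lambda J\equiv J\Lambda$.*

1. *If $\gamma$ has a nonzero diagonal entry, then $k-h\in\mathcal N$.*
2. *If $\gamma$ has a nonzero off-diagonal entry, then $k+h\in\mathcal N$.*

*Proof.* Write $\Lambda$ as a $2\times2$ operator matrix with respect to real and imaginary parts. The hypotheses give
$$\Lambda_{11}V_h=\gamma_{11}V_k,\qquad\Lambda_{22}Y_h=\gamma_{22}Y_k,\qquad\Lambda_{11}\equiv\Lambda_{22}.\tag{9}$$

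If $\gamma_{11}\ne0=\gamma_{22}$, then $\Lambda_{11}/\gamma_{11}$ is Hilbert–Schmidt. This contradicts Lemma 6.2. If $\gamma_{11}=0\neq\gamma_{22}$, the same contradiction arises from $\rho\Lambda_{22}\rho/\gamma_{22}$ and the pair $-h,-k$.

So in case 1 both diagonal entries are nonzero. Put $A=\Lambda_{11}/\gamma_{11}$ and $A'=\Lambda_{22}/\gamma_{22}$. By (6), $A'^\top A=1$. Since $A$ has dense range, it is invertible and $A'=(A^\top)^{-1}$. Multiplying the last relation in (9) by $A^\top$ gives
$$\gamma_{11}A^\top A\equiv\gamma_{22}1 .$$
Hence $\gamma_{11}/\gamma_{22}=e^c$ for some real $c$, and $e^{c/2}A$ is an equivalence operator. It satisfies $e^{c/2}AV_h=V_{k+c}$. Lemma 6.2 gives $k+c-h\in L^2(\mathbb R)$.

For case 2, compose with the local isomorphism $\iota_k(x,y)\mapsto\iota_{-k}(-y,x)$ of Lemma 6.1. By (1), in coordinates it commutes with $J$ modulo Hilbert–Schmidt operators. The new matrix has diagonal entries $-\gamma_{21}$ and $\gamma_{12}$. Case 1 gives $-k-h\in\mathcal N$. ∎

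### Proof of Theorem C

**Part 2.** Sufficiency follows from Lemma 6.1. Conversely, suppose that the tensor products are cocycle conjugate. Theorem A gives a local isomorphism $L$ between the direct sums of the one-particle semigroups. It acts on addits by a symplectic isomorphism $\gamma:\mathbb R^{2p}\to\mathbb R^{2q}$. So $p=q$.

Write $\gamma=(\gamma^{ji})$ in $2\times2$ blocks. The $(j,i)$ block of $L$ sends $\iota_{h_i}(f)$ to $\iota_{k_j}(\gamma^{ji}f)$. This holds for step functions by linearity, and for all $f\in\mathcal D_1^2$ by continuity.

In coordinates, $L$ is a symplectic equivalence operator. By (1), it commutes with $J$ modulo Hilbert–Schmidt operators, and so does each of its blocks. By Lemma 6.3, $\gamma^{ji}=0$ unless $h_i\approx k_j$.

Both $\gamma$ and its transpose are symplectic, so
$$\sum_j\det\gamma^{ji}=1\quad\text{for each }i,\qquad\sum_i\det\gamma^{ji}=1\quad\text{for each }j.$$
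Fix a class of the equivalence relation $\approx$. Sum $\det\gamma^{ji}$ over all pairs with $h_i$ and $k_j$ in that class. The sum equals the number of $h_i$ in the class, and it also equals the number of $k_j$ in the class. This proves part 2.

**Part 1.** The classification is the case $p=q=1$ of part 2. Primeness follows from Theorem B.

If $\alpha^h$ is of type I, it is cocycle conjugate to an ordinary CCR flow [A1]. That flow has index one by Theorem B, so it is $\alpha^0$. Thus $\alpha^h$ is of type I exactly when $h\approx0$, that is, when $h\in\mathcal N$. Otherwise it is of type III, by the dichotomy recalled in §5.

**Part 3.** Let $h\notin\mathcal N$. An automorphism $\theta$ gives $L$ and $\chi$ as in Theorem A, and $L$ acts on addits by some $\gamma\in SL_2(\mathbb R)$. Since $2h\notin\mathcal N$, Lemma 6.3 shows that $\gamma$ is diagonal. With $k=h$, relation (9) gives $\gamma_{11}=\gamma_{22}$. So $L=\pm1$.

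Suppose that $L=1$. Write $\chi|_{Z_t}=e^{2i\sigma(c_t,\cdot)}$ with $c_t\in Z_t$. Uniqueness of $c_t$ and the identity $\chi\circ R_s=\chi$ give $c_{s+t}=c_s+R_sc_t$. Also $c_s=P_sc_t$ for $s\le t$, so $c$ is continuous and is an addit. Hence $\theta_t$ is left multiplication by $W(c_t)$, up to a Borel multiplicative phase $e^{i\mu t}$.

Conversely, every pair $(\mu,c)\in\mathbb R\times\mathbb R^2$ defines an automorphism in this way. These automorphisms multiply by the Heisenberg law
$$(\mu,c)(\mu',c')=(\mu+\mu'+\omega(c,c'),\,c+c').$$

By §4, some automorphism has $L=-1$ and $\chi=1$. Its square is a phase $e^{i\mu t}$. Multiplying it by $e^{-i\mu t/2}$ gives an involution, which splits the extension. ∎

## 7. Proof of Theorem D

Give the set of $E_0$-semigroups on a fixed $B(H)$ the Borel structure generated by the functions $\alpha\mapsto\langle\alpha_t(X)\xi,\eta\rangle$. On $\{0,1\}^{\mathbb N}$, consider the relation
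$$x\,\mathsf E_2\,y\iff\sum_{n:\,x_n\ne y_n}\frac1n<\infty .$$
By Hjorth's turbulence theorem, $\mathsf E_2$ is not Borel reducible to isomorphism of countable structures [H, K]. It suffices to reduce $\mathsf E_2$ to cocycle conjugacy of prime type III flows.

Choose a smooth real even function $b$, supported in $\{1<|\lambda|<2\}$, with $\|b\|_2=1$. Put
$$b_n(\lambda)=2^{-n/2}b(2^{-n}\lambda),\qquad h_x=\sum_{n\ge1}\frac{1+x_n}{\sqrt n}\,b_n .$$
The $b_n$ are orthonormal with disjoint supports, and $[b_n]=2^{-n/2}[b]$. So $h_x\in\mathfrak B$.

Each $h_x$ tends to $0$ at infinity. Hence $h_x\pm h_y$ lies in $\mathcal N$ if and only if it lies in $L^2(\mathbb R)$. Now
$$\|h_x+h_y\|_2^2\ge\sum_n\frac4n=\infty,\qquad\|h_x-h_y\|_2^2=\sum_{n:\,x_n\ne y_n}\frac1n .$$
By Theorem C, every $\alpha^{h_x}$ is prime and of type III. Moreover, $\alpha^{h_x}$ is cocycle conjugate to $\alpha^{h_y}$ exactly when $x\,\mathsf E_2\,y$.

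It remains to check that $x\mapsto\alpha^{h_x}$ is Borel. The function $\log M_b$ is bounded, since it is a Cauchy integral of a smooth compactly supported function. Also
$$\log M_{b_n}(\zeta)=2^{-n/2}\log M_b(2^{-n}\zeta).$$
So $x\mapsto M_{h_x}^{\pm1}$ is continuous into $H^\infty$. Thus $B_{h_x}$ extends to an invertible operator on $L^2(0,\infty)$, and $T_t^\top=B_{h_x}S_t^\top B_{h_x}^{-1}$ is norm continuous in $x$.

Consequently $\alpha_t^{h_x}(W(z))$ is strongly continuous in $x$. By Kaplansky's density theorem, every $X\in B(H)$ is the strong limit of a bounded sequence of linear combinations of Weyl operators. By normality, $x\mapsto\langle\alpha_t^{h_x}(X)\xi,\eta\rangle$ is a pointwise limit of continuous functions, so it is Borel. ∎
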